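\documentclass[11pt,reqno]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\pa}{\partial}
\newcommand{\mN}{\mathcal N}
\newcommand{\mC}{\mathcal C}
\newcommand{\mB}{\mathcal B}
\newcommand{\mE}{\mathcal E}
\newcommand{\mL}{\mathcal L}
\newcommand{\sE}{\mathsf E}

\title{Prescribed motion of Sobolev norms for all times\\ for the Kirchhoff equation on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

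\begin{document}
\maketitle

\begin{abstract}
We prove that the Sobolev norm of a small solution of the Kirchhoff equation on $\T^d$, $d\ge1$, can follow an arbitrary prescribed function for all times, up to a change of time with derivative close to one. For solutions of size $\e$, the function may oscillate with any amplitude from order $\e^2$ to a large multiple of $\e$. The only other restriction is a bound on its slope, which is optimal up to a logarithmic factor. In particular, the chaotic oscillations that Baldi, Giuliani, Guardia and Haus found on a finite time interval can last forever and can be as large as the solution itself, and the stability time $\e^{-4}$ of Baldi and Haus is sharp up to a power of $\log\e^{-1}$. The proof builds a network of resonant triplets from a simplicial complex and obtains the orbits as constrained minimizers of the action.
\end{abstract}

\tableofcontents

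\section{Introduction and main result}

This paper concerns small real solutions of the Kirchhoff equation
\begin{equation}\label{K}
\pa_{tt}u-\Big(1+\int_{\T^d}|\nabla u|^2\,dx\Big)\Delta u=0,\qquad x\in\T^d=(\R/2\pi\Z)^d,\quad d\ge1 .
\end{equation}
All our solutions have zero average in $x$, and we measure them by
\[
\mN_s(t):=\big(\||D_x|^su(t)\|_{L^2}^2+\||D_x|^{s-1}\pa_tu(t)\|_{L^2}^2\big)^{1/2}.
\]
By conservation of energy, $\mN_1$ is almost constant along small solutions. We ask how the other norms can move.

The Cauchy problem is locally wellposed for $s\ge3/2$, see \cite{AP}. The Fourier support is invariant, so trigonometric polynomials give global solutions. Baldi and Haus \cite{BH1} proved that if $\mN_s(0)=\e$ is small, with $s\ge3/2$ for $d=1$ and $s\ge2$ for $d\ge2$, then $\mN_s(t)\le C\e$ for $0\le t\le c\e^{-4}$. In \cite{BH2} they showed that the next step of the normal form leaves nontrivial interactions within triplets of frequencies $k_1+k_2=k_3$. Longer stability times are known under nonresonance conditions on the data, see \cite{BH3} and, for most data in dimension one, Liu and Xiang \cite{LX}.

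On the side of instability, the closest work is that of Baldi, Giuliani, Guardia and Haus \cite{BGGH}, which follows the approach of \cite{GGMP}. Using two triplets, they constructed solutions for which $\mN_{3/2}$ is close to $\e$ and oscillates with amplitude of order $\e^2$. The $j$-th oscillation lasts a constant times $\e^{-3}(m_j+\theta_j)$, where $(m_j)$ is any sequence of large integers and $0\le\theta_j<1$. This description rests on a Gronwall estimate and holds for $t\le K\e^{-3}\log\e^{-1}$, so it covers at most a multiple of $\log\e^{-1}$ oscillations. We also mention that Ghisi and Gobbino \cite{GG} recently found transverse heteroclinic connections between simple modes for a Kirchhoff equation with a specially designed nonlinearity. For Schr\"odinger equations, large growth of Sobolev norms in finite time is proved for instance in \cite{CKSTT,MM}.

Here we improve the theorem of \cite{BGGH} in three ways. The time interval is the whole line, the oscillations can be as large as the solution, and the entire graph of the norm is prescribed.

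\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $d\ge1$, $s\in\R\setminus\{1\}$ and $M\ge1$. There are constants $C_*=C_*(s)$ and $R_0=R_0(s,M)$ such that the following holds. Let $\e>0$ and $R_0\le R\le M/\e$, and let
\[
F:\R\to[\e,\e+R\e^2],\qquad \operatorname{Lip}(F)\le\e^5(\log R)^{-C_*}.
\]
Then there exist a global solution $u$ of \eqref{K} and a diffeomorphism $\sigma$ of $\R$, with $\sigma(0)=0$, such that
\begin{equation}\label{main}
\big|\mN_s(t)-F(\sigma(t))\big|\le\e^2(\log R)^{C_*},\qquad
|\sigma'(t)-1|\le\frac{(\log R)^{C_*}}{R}\qquad\forall t\in\R .
\end{equation}
The Fourier support of $u$ is finite, depends only on $s$ and $R$, and is contained in $\{|k|\le(\log R)^{C_*}\}$.
\end{theorem}

The regime of \cite{BGGH} corresponds to $R$ fixed and $\e\to0$. At the other end, $R=M/\e$, the function $F$ ranges over $[\e,(1+M)\e]$. We state three consequences.

\begin{corollary}[Chaotic oscillations for all times]\label{cor:osc}
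With $\e,R$ as in Theorem \ref{thm:main}, put
\[
B_\e=\tfrac12R\e^2,\qquad A_\e=\e+B_\e,\qquad \delta_\e=\e^2(\log R)^{C_*},\qquad \Theta=4R(\log R)^{C_*}\e^{-3}.
\]
For every sequence $(m_j)_{j\in\Z}$ of positive integers there are a global solution and times $t_j<\bar t_j<t_{j+1}$ with the following properties, for all $j\in\Z$. On $[t_j,\bar t_j]$ one has $\mN_s\ge A_\e-\delta_\e$, and the maximum of $\mN_s$ is within $\delta_\e$ of $A_\e+B_\e$. On $[\bar t_j,t_{j+1}]$ one has $\mN_s\le A_\e+\delta_\e$, and the minimum of $\mN_s$ is within $\delta_\e$ of $A_\e-B_\e$. Moreover
\[
\Big|\frac{t_{j+1}-t_j}{\Theta(m_j+\frac12)}-1\Big|\le\frac{2(\log R)^{C_*}}R .
\]
In particular, $t_{j+1}-t_j=\Theta(m_j+\theta_j)$ with $0<\theta_j<1$ whenever $m_j\le\sqrt R$.
\end{corollary}

\begin{corollary}[Sharpness of the time $\e^{-4}$]\label{cor:growth}
Let $s\ne1$ and $M\ge1$. For every small $\e$ there is a global solution with finite Fourier support such that
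\[
\mN_s(0)\le\e,\qquad \mN_s(T)\ge M\e\qquad\text{for some }\ 0<T\le\e^{-4}(\log\e^{-1})^{C_*+1}.
\]
\end{corollary}

\begin{corollary}[Arbitrary range]\label{cor:range}
Let $s>1$, $0<a<b<\infty$ and $\delta>0$. There is $\nu>0$ such that, for every $F:\R\to[a,b]$ with $\operatorname{Lip}(F)\le\nu$, some global solution satisfies $|\mN_s-F\circ\sigma|\le\delta$ on $\R$, where $\sigma(0)=0$ and $|\sigma'-1|\le\delta$.
\end{corollary}

\begin{remark}[Optimality]
The value $s=1$ has to be excluded, because of the conservation of energy. The power $\e^5$ cannot be improved. Indeed, let $s\ge3/2$ if $d=1$, and $s\ge5/2$ if $d\ge2$. The normal form transformation of \cite{BH1,BH2}, recalled in \cite[Section 2]{BGGH}, changes $\mN_s$ by at most $C\mN_s^3$, and the time derivative of the transformed norm is at most $C\mN_s^5$ in absolute value. Hence every solution of size $\e$ satisfies
\[
|\mN_s(t)-\mN_s(t')|\le C(\e^3+\e^5|t-t'|).
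\]
\end{remark}

\begin{remark}[What is not proved]
We do not know whether the logarithms can be removed, or whether $\sigma$ can be taken equal to the identity. Omitting $\sigma$ in \eqref{main} adds an error at most $\e^5|t|/R$, which is small compared with $R\e^2$ for $|t|\ll R^2\e^{-3}$. Because of $\sigma$, one feature of \cite{BGGH} is not recovered for fixed $R$. There the $\theta_j$ do not depend on $\e$, and they lie in $[0,1)$ even when $m_j$ is of order $\log\e^{-1}$. In Corollary \ref{cor:osc} the $\theta_j$ may depend on $\e$, and such $m_j$ are covered by taking, for example, $R=(\log\e^{-1})^3$.
\end{remark}

\subsection{Main ideas of the proof}

After a normal form and a rescaling (Section \ref{sec:nf}), the dynamics on a finite set $\Gamma$ of modes is close to a mechanical system whose potential has one cosine for each triplet in $\Gamma$. In these units we have to move the momentum over a distance of order $R$, at almost unit speed.

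In Section \ref{sec:net} we take for $\Gamma$ the edges of a two-dimensional simplicial complex, so that the triplets are its triangles. Near the minimum of the potential term of the Lagrangian, the triplets impose linear relations on certain angles, and we can choose these relations freely. A single resonance acts on the momentum only in a layer of bounded width, so about $R$ different resonant configurations are needed along the way. We obtain them from about $\log R$ relations by iterating the tent map.

In Section \ref{sec:var} each of these relations is coupled to a pendulum with two wells. If the pendulum changes well at the right moments, a rotating phase produces on average a restoring force, which keeps the orbit near a prescribed curve. We minimize the action among the paths that respect this schedule, and we show that the minimizers do not touch the constraints. The estimates are local in time and only require the remainder of the normal form to be uniformly small. This is why no restriction on the time interval appears.

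Several ingredients come from elsewhere. The use of a pendulum to move actions goes back to Arnold \cite{Ar}, and constrained minimization in this context to Mather \cite{Ma} and Bessi \cite{Be}. Bourgain and Kaloshin \cite{BK} showed, for perturbations designed for the purpose, that long-time stability of quasi-convex systems fails when the dimension is logarithmic in the size of the perturbation. Iterated degree-two attachments are a known source of exponentially small eigenvalues of simplicial complexes, see \cite{BMN}. Repeated folding as a way to describe exponentially many directions appears in \cite{BN}. We also use Widman's hole-filling argument \cite{Wi}.

\medskip
\noindent\textbf{Notation.} From now on $\ell:=\log R$ and $\eta:=\ell^{-A}$. The letters $c,C$ denote positive constants depending at most on $s$. We write $X\lesssim Y$, or $X=O(Y)$, if $|X|\le\ell^CY$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. \emph{These exponents never depend on $A$.} Only finitely many of them occur, and we fix $A=A(s)$ so large that $\eta^{1/4}$ beats all the corresponding powers of $\ell$. After that, $R$ is taken large depending on $s$, $A$ and $M$. Vector norms are Euclidean.

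\section{The effective Hamiltonian}\label{sec:nf}

Let $\Gamma$ be a set of positive integers with $\max\Gamma\lesssim1$. We look for $u=\sum_{k\in\Gamma}\tilde q_k(t)\,\mathsf e_k(x)$, where $\mathsf e_k$ is $\sin(kx_1)$ normalized in $L^2(\T^d)$. Then \eqref{K} becomes
\begin{equation}\label{ode}
\ddot{\tilde q}_k+k^2\Big(1+\sum_{j\in\Gamma}j^2\tilde q_j^2\Big)\tilde q_k=0,\qquad k\in\Gamma .
\end{equation}

\subsection{A change of time}

The normal form is easier to compute for the auxiliary Hamiltonian
\[
K(q,p):=\sum_kE_k+\big(\sqrt{1+X}-1\big)^2,\quad
E_k:=\tfrac12(p_k^2+k^2q_k^2),\quad X:=\tfrac12\sum_k(k^2q_k^2-p_k^2).
\]

\begin{lemma}\label{lem:time}
Let $(q,p)(\mathsf t)$ be a global orbit of $K$ with $\sum E_k\le1/4$. Put $\lambda=(1-K)^{-1/2}$ and define $t$ by $d\mathsf t/dt=\lambda\sqrt{1+X}$. Then $\tilde q=\lambda q$ solves \eqref{ode} for $t\in\R$, and $d\tilde q/dt=\lambda^2p$.
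\end{lemma}

\begin{proof}
With $\varrho=\sqrt{1+X}$ we have $K=\sum j^2q_j^2+2-2\varrho$. Hence $dq_k/d\mathsf t=p_k/\varrho$ and $dp_k/d\mathsf t=-k^2q_k(2\varrho-1)/\varrho$. It follows that $d\tilde q/dt=\lambda^2p$ and $\ddot{\tilde q}_k=-\lambda^2(2\varrho-1)k^2\tilde q_k$. Finally, $\lambda^2(2\varrho-1)=\lambda^2(1-K+\sum j^2q_j^2)=1+\sum j^2\tilde q_j^2$.
\end{proof}

\subsection{Normal form and rescaling}

A \emph{triplet} is $\tau=(k_1,k_2,k_3)\in\Gamma^3$ with $k_1\le k_2$ and $k_1+k_2=k_3$. For $\theta,E\in\R^\Gamma$ we set
\[
\varphi_\tau(\theta):=k_1\theta_{k_1}+k_2\theta_{k_2}-k_3\theta_{k_3},\qquad
c_\tau(E):=\tfrac34E_{k_1}E_{k_2}E_{k_3},
\]
with $\frac38$ in place of $\frac34$ if $k_1=k_2$.

\begin{proposition}\label{prop:nf}
Let $0<\beta\lesssim1/R$. On $\{(\theta,y)\in\R^\Gamma\times\R^\Gamma:\max_k|\beta y_k|\le\ell\}$ there is a smooth Hamiltonian, $2\pi/k$-periodic in $\theta_k$, of the form
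\begin{equation}\label{H}
\begin{gathered}
H(\theta,y)=\Omega\cdot y+\tfrac12|y|^2-W(\beta y,\theta)+\mathcal R(\theta,y),\qquad \Omega=4\beta^{-3}(1,\dots,1),\\
W(E,\theta)=W_0(E)+\sum_\tau c_\tau(E)\big(1-\cos\varphi_\tau(\theta)\big).
\end{gathered}
\end{equation}
Here $W_0$ is a cubic polynomial with coefficients $O(1)$, and $\mathcal R$ is $O(\beta^2)$ together with its derivatives of order at most two. Every global orbit $(\theta,y)(t')$ of $H$ with $\beta y_k\ge1/R$ for all $k$ gives a global solution of \eqref{ode} such that
\begin{equation}\label{back}
\mN_s(t)^2=2\beta^3\sum_kk^{2s-2}y_k(t')+O(\beta^4),\qquad
\frac{dt'}{dt}=\frac{\beta^3}2\big(1+O(\beta^2)\big).
\end{equation}
\end{proposition}

\begin{proof}
Put $kq_k=\sqrt{2E_k}\sin(k\theta_k/2)$ and $p_k=\sqrt{2E_k}\cos(k\theta_k/2)$. In the time $2\mathsf t$ the variables $(\theta,E)$ are canonical. Let $Z_{\pm k}=\frac12E_ke^{\pm ik\theta_k}$ and $Y=-X=\sum_{j\in\pm\Gamma}Z_j$. Expanding in powers of $E$,
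\[
K=K_1+K_2+K_3+\dots,\qquad K_1=\sum E_k,\quad K_2=\tfrac14Y^2,\quad K_3=\tfrac18Y^3 .
\]
The only nonzero brackets among the $Z_j$ and $E_k$ are, up to the order, $\{Z_j,E_{|j|}\}=ijZ_j$ and $\{Z_j,Z_{-j}\}=\frac{ij}2E_{|j|}$. Denote by $[\,\cdot\,]$ the resonant part of a polynomial, which consists of the monomials whose $Z$-indices add up to zero.

Solve $\{K_1,G_2\}=[K_2]-K_2$, with $G_2$ a quadratic polynomial in the $Z_j$. After composition with the time-one flow of $G_2$, the quadratic part is $[K_2]=\frac18|E|^2$ and the cubic part is $K_3+\frac12\{K_2+[K_2],G_2\}$. Both entries of this bracket are quadratic in the $Z_j$, so it is a combination of monomials $E_kZ_jZ_{j'}$. Such a monomial is resonant only if $j'=-j$, and then it depends only on $E$. On the other hand, counting ordered triples gives $[K_3]=\frac14\sum_\tau c_\tau(E)\cos\varphi_\tau$. The time-one flow of a cubic polynomial $G_3$ removes the nonresonant cubic terms.

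All divisors are nonzero integers, so all coefficients are $O(1)$. Hence the composition $\Psi$ of the two flows is analytic on a complex domain $|E_k|\le\ell^{-C}$, $|\operatorname{Im}\theta_k|\le\ell^{-C}$, where $K\circ\Psi$ is bounded, and it moves $E$ by $O(|E|^2)$. The remainder vanishes to fourth order at $E=0$. By Cauchy estimates, a derivative of it of total order at most two, and of order $i$ in $E$, is $O(|E|^{4-i})$. We now set $E=\beta^3y$, $H=4\beta^{-6}K\circ\Psi$ and $t'=\beta^3\mathsf t/2$, and we obtain \eqref{H}.

Along an orbit with $\beta y_k\ge1/R$, the original actions $\beta^3y_k+O(\beta^4)$ are positive and $O(\beta^2)$. So Lemma \ref{lem:time} applies and gives \eqref{back}.
\end{proof}

\section{The effective system with many triplets}\label{sec:net}

\subsection{A simplicial complex}

Let $A_0\ge12$ be a universal constant, to be fixed in Lemma \ref{lem:harm}. Define the integers $I,J,j_0$ by
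\[
m:=2^I\in[\eta^{-A_0},2\eta^{-A_0}),\qquad 2^J\in[R/m,2R/m),\qquad 2^{j_0}\in[\eta^{-1},2\eta^{-1}).
\]
The index $\nu$ runs over the symbol $*$ and the pairs $(j,\pm)$, $0\le j<J$. We introduce symbols
\[
a_J,\qquad b_0,\dots,b_J,\qquad f_\nu,
\]
called \emph{roots}. Each root $\gamma=\gamma^0$ has a \emph{train} of further symbols $\gamma^1,\dots,\gamma^n$, where $n=I$ for the roots $f_\nu$ and $n=3I$ for the others. The \emph{generators} are the roots, the elements of their trains, and $a_0,\dots,a_{J-1}$. We consider two families of linear forms in the generators. The \emph{gears} are
\[
a_{j+1}-2a_j\quad(0\le j<J),\qquad\gamma^{i}-2\gamma^{i-1}\quad(1\le i\le n).
\]
The \emph{weak forms}, of type $0,1,2$ respectively, are
\begin{equation}\label{weak}
2f_\nu,\qquad a_{j_0}+f_\nu,\qquad\Phi_\nu+f_\nu,
\end{equation}
where
\[
\Phi_*:=b_0+2a_0,\qquad\Phi_{j,\pm}:=b_j\pm b_{j+1}+a_j+a_0 .
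\]

Take a bouquet of oriented circles, one for each generator, each divided into three edges. For each form, attach a disc along a word of length at most five that represents it. Triangulate the discs, using finitely many fixed patterns with interior vertices, so as to obtain a simplicial complex. Let $\mathcal X$ be its barycentric subdivision. Then any three mutually adjacent vertices of $\mathcal X$ span a triangle, and every closed disc contains the base point. Since $J\le2\ell$ and $I\le CA\log\ell$, the complex has at most $\ell^2$ edges. In the disc of each weak form we \emph{mark} one triangle whose vertices lie in the open disc.

A \emph{cochain} is an odd real function on the oriented edges. Its \emph{periods} are its sums along the circles, and its \emph{fluxes} are its sums along the boundaries of the triangles. The total flux through a disc is the corresponding form evaluated at the periods. For a function $g$ on the vertices, $dg$ is the cochain of its increments.

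\begin{lemma}\label{lem:top}
\emph{(i)} Given periods on which all gears vanish, there is a cochain with these periods and zero flux through all unmarked triangles. On each closed disc it is bounded by $C$ times the largest modulus of the periods of the circles in that disc.

\emph{(ii)} If all periods of a cochain, and its fluxes through all unmarked triangles, are at most $\delta$ in modulus, then it is within $C\delta$ of some $dg$ on every edge.
\end{lemma}

\begin{proof}
(i) Spread each period evenly over its circle. Extend to each disc by solving the flux equations one at a time along a spanning tree of its dual graph, ending at the marked triangle if there is one. For a gear, the last equation holds because the total flux is zero.

(ii) The marked fluxes are at most $C\delta$ as well. Choose a spanning tree of each circle, and extend their union inside each closed disc to a spanning tree of that closed disc. This gives a spanning tree of $\mathcal X$. Subtract $dg$ so that the cochain vanishes on it. The value on any other edge is then the sum along a cycle lying in one closed disc. This cycle is a combination of the circles and triangle boundaries of that disc, with bounded coefficients.
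\end{proof}

\subsection{The Fourier support}

Give each vertex of $\mathcal X$ the color $0$, $1$ or $2$, equal to the dimension of the simplex of which it is the barycenter. Then add $3i+3$ to the colors of the vertices of the marked triangles of type $i$. Adjacent vertices have different colors, and we orient each edge towards the larger one. Let $L$ be the least integer with $2^{2L|s-1|}\ge\ell^{10}$, let $N=\lceil\ell^{10}\rceil$, and let $k_*=2^{L+1}N$. For a function $\iota$ from the vertices to $\{0,\dots,N\}$ we put
\[
P:=2^L(2N\cdot\text{color}+\iota),\qquad k_e:=dP(e)\in[k_*/2,12k_*].
\]
Let $o$ be one of the six edges of the last circle in the train of $b_J$. It will be chosen in Lemma \ref{lem:harm}. The \emph{chain} consists of the integers $2^{\pm i}k_o$, $1\le i\le L$, where $\pm$ is the sign of $s-1$. We define $\Gamma$ as the union of the chain and of all the $k_e$. Note that $L\le C\log\ell$ and $\max\Gamma\lesssim1$.

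\begin{lemma}\label{lem:trip}
One can choose $\iota$ so that, for every $o$, these frequencies are distinct and the only triplets in $\Gamma$ are the triangles of $\mathcal X$ and the triplets $(k,k,2k)$ formed by consecutive terms of $k_o,2^{\pm1}k_o,\dots,2^{\pm L}k_o$.
\end{lemma}

\begin{proof}
Regard the numbers $\pm2^ik_e$, $|i|\le L$, as linear forms in the values of $P$. There are at most $2\ell^9$ sums of two or three of them. A sum which is not the zero form vanishes for a fraction at most $1/(N+1)$ of the functions $\iota$. So for some $\iota$ only the formal relations hold.

Three edge forms cancel only if the edges form a cycle, which bounds a triangle. In a formal relation that contains a mode of the chain, all terms are multiples of the form $k_o$. Indeed, $\pm k_e\pm k_{e'}$ equals $2^ik_o$, $i\ne0$, only if $e=e'=o$, and $k_e$ is a multiple of $k_o$ only if $e=o$. Finally, $2^i+2^{i'}$ is a power of two only if $i=i'$.
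\end{proof}

We call \emph{locks} all triplets except the marked triangles. A vector $v\in\R^\Gamma$ defines the cochain $e\mapsto k_ev_e$, where $v_e:=v_{k_e}$. We denote its periods by $a_j(v)$, $b_j(v)$, and so on. For a triangle $\tau$, the number $\varphi_\tau(v)$ is, up to sign, the flux of this cochain. Let
\[
V:=\{v:\varphi_\tau(v)=0\text{ for all locks }\tau\},\qquad V_0:=\{v\in V:\text{all periods of $v$ vanish}\}.
\]
On $V$ the coordinates of the chain are all equal to $v_o$, and the phases $\varphi_\tau$ of the marked triangles are, up to sign, the weak forms \eqref{weak}. By Lemma \ref{lem:top}, the space $V_0$ corresponds to the cochains $dg$, and the periods of the roots are coordinates on $V/V_0$.

Taking $g=P$ shows that $\Omega\in V_0$. The functions $g$ with values in $2\pi\Z$ give a lattice $\mathcal Z\subset V_0$. The Hamiltonian $H$ is $\mathcal Z$-periodic in $\theta$, and every point of $V_0$ is within $O(1)$ of $\mathcal Z$.

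\begin{lemma}\label{lem:stiff}
For $z\perp V$ one has $|z|\lesssim\max_{\tau\ \mathrm{lock}}|\varphi_\tau(z)|$.
\end{lemma}

\begin{proof}
Call the maximum $\delta$. The gears are at most $C\delta$ on the periods of $z$. Subtract an element of $V$ with the same periods as $z$ on the last circle of every train. Going back along the gears divides periods by two, up to errors $C\delta$. Hence all periods of the difference are at most $C\delta$. By Lemma \ref{lem:top}(ii), after subtracting an element of $V_0$, all edge coordinates are $O(\delta)$. The locks of the chain give the same bound for the remaining coordinates.
\end{proof}

\subsection{An almost orthogonal basis}

For a root $\gamma$, let $h_\gamma\in V\cap V_0^\perp$ have period $1$ on $\gamma$ and $0$ on the other roots. It is the shortest vector in its class modulo $V_0$. Let $D_i$ be the closed disc of the gear $\gamma^i-2\gamma^{i-1}$. Let $\Gamma_\gamma$ consist of the edges of $D_1\cup\dots\cup D_n$ that are not on the circle $\gamma$, together with the chain if $\gamma=b_J$. The sets $\Gamma_\gamma$ are disjoint and contain no edge of a marked triangle.

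\begin{lemma}\label{lem:harm}
For a suitable universal $A_0$ and a suitable choice of $o$:
\begin{itemize}
\item[\emph{(i)}] $c\,2^n\le k_*|h_\gamma|\le C\sqrt{1+L}\,2^n$;
\item[\emph{(ii)}] the part of $h_\gamma$ outside $\Gamma_\gamma$ has norm $O(\eta^52^n)$;
\item[\emph{(iii)}] $k_*|(h_{b_J})_o|\ge c\,m^3/(1+L)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The lower bound holds because the period on $\gamma^n$ is $2^n$. Lemma \ref{lem:top}(i) gives a vector $v$ in the class of $h_\gamma$ with $k_*|v_e|\le C2^i$ on $D_i$ and $k_*|v_e|\le C$ on all other discs. This gives the upper bound.

(ii) Write $k_e(h_\gamma)_e=k_ev_e+dg(e)$, with $g=0$ at the base point. Let $\mathcal X_i$ be the union of all closed discs other than $D_{i+1},\dots,D_n$. Let $S_i$ be the sum of the squared coordinates of $h_\gamma$ over $\mathcal X_i$, including the chain if $o\subset\mathcal X_i$.

For $1\le i<n$, replace $g$ by $0$ on the vertices of $\mathcal X_i$. The new vector equals $v$ on $\mathcal X_i$, and it is unchanged on the circle $\gamma^{i+1}$ and outside $\mathcal X_{i+1}$. On $D_{i+1}$ we have $\max|g|\le C\max|dg|$, and no edge of $D_{i+1}$ lies in $\mathcal X_{i-1}$. Minimality of $h_\gamma$ therefore gives
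\[
S_{i+1}\le C_1(S_{i+1}-S_{i-1})+O(4^i),\qquad\text{hence}\qquad S_{i-1}\le(1-C_1^{-1})S_{i+1}+O(4^i),
\]
with a universal $C_1\ge2$. Since $S_n\lesssim4^n$, iteration gives $S_0\lesssim(1-C_1^{-1})^{n/2}4^n=:4^{(1-c_0)n}$. We fix $A_0=\max(12,5/c_0)$, so that $2^{-c_0n}\le\eta^5$.

(iii) Let $|\cdot|_0$ be the norm of the edge coordinates, which does not depend on $o$. On $V$ we have $|v|^2=|v|_0^2+Lv_o^2$. Let $h^0$ minimize $|\cdot|_0$ in the class of $h=h_{b_J}$. Its period on the last circle of the train is $m^3$, so we can choose $o$ with $k_*|h^0_o|\ge cm^3$. For $v=h-h^0\in V_0$, the two orthogonality conditions give $v_o^2\le|v|_0^2=-Lh_ov_o$. Thus $|v_o|\le L|h_o|$ and $|h_o^0|\le(1+L)|h_o|$.
\end{proof}

Let $\Pi$ be the span of $h_{a_J},h_{b_0},\dots,h_{b_J}$, and let $\mathbf f_\nu$ be the component of $h_{f_\nu}$ orthogonal to $\Pi$. By Lemma \ref{lem:harm}(ii), the vectors $h_\gamma/|h_\gamma|$ have mutual scalar products $O(\eta^5)$. Hence, with $b=(b_0,\dots,b_J)$ and $m_\nu:=|h_{f_\nu}|\approx m$,
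\begin{gather}
|v|\approx m^3\big(|a_J(v)|+|b(v)|\big)\qquad\text{for }v\in\Pi,\label{Pi}\\
\Big|\sum\zeta_\nu\mathbf f_\nu\Big|^2=\big(1+O(\eta^5)\big)\sum m_\nu^2\zeta_\nu^2,\qquad
|a_J(\mathbf f_\nu)|+|b(\mathbf f_\nu)|\lesssim m^{-2}.\label{ff}
\end{gather}
The last bound is \eqref{Pi} applied to $h_{f_\nu}-\mathbf f_\nu$. Moreover, unit vectors of $\Pi$ have coordinates $O(\eta^5)$ on the edges of the marked triangles.

\subsection{A curve of actions}

Let $\langle\,\cdot\,\rangle$ be a smooth, even, $1$-Lipschitz function with $|t|\le\langle t\rangle\le\max(1,|t|)$. For $\mu\in[0,\ell^{-3}]$ define
\[
\mathsf b_J=2^J\mu,\qquad\mathsf b_j=\langle\mathsf b_{j+1}\rangle-2^j,\qquad
\mathbf d(\mu)=h_{a_J}+2^{-J}\sum_{j=0}^J\mathsf b_jh_{b_j},\qquad\mathbf n=\frac{\mathbf d}{|\mathbf d|}.
\]
By induction, $|\mathsf b_j|\le2^j$ and $|\mathsf b_j'|\le2^J$. The ratio $\Phi_\nu(\mathbf n)/a_0(\mathbf n)$ equals $\mathsf b_0+2$ for $\nu=*$, and $\langle\mathsf b_{j+1}\rangle\pm\mathsf b_{j+1}+1$ for $\nu=(j,\pm)$. Therefore
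\begin{equation}\label{tent}
\begin{aligned}
&\Phi_\nu(\mathbf n)\ge a_0(\mathbf n)>0&&\text{for all }\nu,\\
&\Phi_\nu(\mathbf n)\le3a_0(\mathbf n)&&\text{for $\nu=*$ and, for each $j$, for at least one of $(j,\pm)$.}
\end{aligned}
\end{equation}

The period of $\mathbf d$ on the last circle of the train of $a_J$ is $m^3$. With Lemma \ref{lem:harm}(i), this gives $cm^3\le k_*|\mathbf d|\le C\sqrt{1+L}\,m^3$ and $|\mathbf n'|\le|\mathbf d'|/|\mathbf d|\le\ell^2$. By parts (ii) and (iii) of the same lemma,
\begin{equation}\label{no}
\mathbf n_o'=\frac{(h_{b_J})_o}{|\mathbf d|}\Big(1-\mu\frac{|\mathbf d|'}{|\mathbf d|}\Big)+O(\eta^5),\qquad
|\mathbf n_o'|\ge\frac{c}{(1+L)^{3/2}}\ge\frac2\ell .
\end{equation}

\begin{lemma}\label{lem:curve}
There exist $\beta\approx\e$, $U\approx R$ and $y_0\in V_0$ such that $\sE(\mu):=\beta(y_0+U\mathbf n(\mu))$ has the following properties on $[0,\ell^{-3}]$.
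\begin{itemize}
\item[\emph{(i)}] $\eta^4\le\sE_k\le C$ for all $k$. One has $c_\tau(\sE)\gtrsim\eta^4$ for the locks, and $c_\tau(\sE)\approx\eta^8,\eta^{10},\eta^{11}$ for the marked triangles of type $0,1,2$ respectively.
\item[\emph{(ii)}] The function $\mathcal M(\mu):=2\beta^2\sum_kk^{2s-2}\sE_k(\mu)$ satisfies $|\mathcal M'|\ge R\e^3$, and its range contains $[\e^2,(\e+R\e^2)^2]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Sigma\approx1$ be the sum of $k^{2s-2}$ over $k_o$ and the chain. By the choice of $L$, we have $\sum_{e\ne o}k_e^{2s-2}\le\ell^{-7}\Sigma$. Define $\beta$ and $U$ by
\[
2\beta^2\Sigma=\ell^6\e^2,\qquad r:=\beta U=\e R/\ell\le M/\ell .
\]
Let $\beta y_0\in V_0$ correspond to the cochain $k_*\,dg$, where $g$ is the color, modified in two places. On a marked triangle with colors $i-1,i,i+1$ we take the values $i-\eta^{\alpha/3}$, $i$, $i+\eta^{\alpha/3}$, where $\alpha=8,10,11$ according to the type. At the endpoints of $o$, which have colors $0$ and $1$, we take the values $(1-t)/2$ and $(1+t)/2$, where $|t|\le1/2$ is a parameter. On all edges other than $o$ and those of the marked triangles, $dg\ge1/4$, so that $c\le\sE_e\le C$. On a marked triangle, $\sE_e\approx\eta^{\alpha/3}$, because $\mathbf n_e=O(\eta^5)$.

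We have
\[
\frac{\mathcal M}{\ell^6\e^2}=\sE_o+\frac1\Sigma\sum_{e\ne o}k_e^{2s-2}\sE_e,\qquad \sE_o=\frac{k_*}{k_o}\,t+r\,\mathbf n_o .
\]
The last sum, divided by $\Sigma$, is at most $C\ell^{-7}$, and its derivative is at most $r\ell^{-5}$. By continuity we can choose $t$ so that $\min\mathcal M=\e^2$. Then $\sE_o\ge\ell^{-6}/2$, and the coordinates of the chain equal $\sE_o$. An unmarked triangle contains at most one edge of a marked one, so (i) follows.

By \eqref{no}, $|\mathcal M'|\ge\ell^5\e^2r=\ell^4R\e^3$. Thus the range of $\mathcal M$ has length at least $\ell R\e^3\ge(2+M)R\e^3\ge(\e+R\e^2)^2-\e^2$.
\end{proof}

\section{Orbits along a prescribed path}\label{sec:var}

Let $H$ be given by Proposition \ref{prop:nf}, with $\Gamma$ and $\beta$ as in Section \ref{sec:net}. The goal of this section is the following statement.

\begin{proposition}\label{prop:orbit}
Let $\mu:\R\to[0,\ell^{-3}]$ be smooth, with $|\mu'|\le m^{-4}R^{-1}$, and put
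\[
\bar v(\vs):=U\mathbf n(\mu(\vs)),\qquad\bar y(\vs):=y_0+\bar v(\vs).
\]
Then there exist a global orbit $(\theta,y)(t)$ of $H$ and a smooth function $\vs(t)$, with $\vs(0)=0$, such that
\[
|y(t)-\bar y(\vs(t))|\le m^2,\qquad|\dot\vs(t)-1|\le m^2/R\qquad\forall t\in\R .
\]
\end{proposition}

\subsection{Coordinates and the Lagrangian}

We have $|\bar v|=U$, $|\bar v'|\lesssim m^{-4}$ and $a_0(\bar v)\approx m^{-2}$. Let $\bar\theta(\vs)=\int_0^\vs\bar v\in\Pi$. Since $a_0(\bar\theta)$ is a diffeomorphism of $\R$, every $\theta\in\R^\Gamma$ can be written in a unique way as
\begin{equation}\label{coord}
\theta=\theta_0+\big(\bar\theta(\vs)+\xi\big)+\sum_\nu\zeta_\nu\mathbf f_\nu+z,\qquad
\theta_0\in V_0,\quad\xi\in\Pi,\quad a_0(\xi)=0,\quad z\perp V .
\end{equation}
The four summands are orthogonal. From now on $\vs,\xi,\zeta,z$ are functions of $\theta$, and we write
\[
b:=b(\xi),\qquad\psi_\nu:=\Phi_\nu(\xi),\qquad\bar\Phi_\nu(\vs):=\Phi_\nu(\bar\theta(\vs)),\qquad\phi(\vs):=a_{j_0}(\bar\theta(\vs)).
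\]
Thus $\psi_*=b_0$ and $\psi_{j,\pm}=b_j\pm b_{j+1}$. By \eqref{Pi} and \eqref{tent},
\begin{equation}\label{freq}
|\xi|\approx m^3|b|,\qquad\bar\Phi_\nu'\gtrsim m^{-2},\qquad|\bar\Phi_\nu''|\lesssim m^{-7},\qquad\phi'\approx\eta^{-1}m^{-2}.
\end{equation}
For a path $\theta(t)$ we put $w:=\dot\theta-\Omega-\bar y(\vs)$. Its component in $\Pi$ is $w_\Pi=(\dot\vs-1)\bar v+\dot\xi$, and $|a_0(w_\Pi)|\lesssim2^{-J}m^{-3}|w|$. Hence
\begin{equation}\label{kin}
\dot\vs=1+O(|w|/R),\qquad|\dot b|\lesssim m^{-3}|w| .
\end{equation}

Next we freeze the coefficients of the potential. Let $\hat W(\theta):=W(\beta\bar y(\vs),\theta)$ and
\[
\tilde H:=\Omega\cdot y+\tfrac12|y|^2-\hat W(\theta)+\chi_0\Big(\frac{|y-\bar y(\vs)|^2}{R}\Big)\big(\hat W(\theta)-W(\beta y,\theta)+\mathcal R\big),
\]
where $\chi_0$ is a smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $\tilde H$ is defined everywhere, and $\tilde H=H$ where $|y-\bar y|\le R^{1/2}$. Since $\beta\lesssim1/R$, the last term is $O(R^{-1/2})$ together with its first two derivatives in $y$. Also $\pa_\theta\tilde H=O(1)$.

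So $\tilde H$ is uniformly convex in $y$, and its Legendre transform is a smooth Lagrangian $\tilde L=\frac12|\dot\theta-\Omega|^2+\hat W+O(R^{-1/2})$. We minimize the action of
\begin{equation}\label{L}
\begin{aligned}
\mL&:=\tilde L-y_0\cdot\dot\theta+\Omega\cdot y_0+\tfrac12|y_0|^2+\tfrac12U^2\\
&\phantom{:}=\tfrac12|\dot\theta-\Omega-y_0|^2+\tfrac12U^2+\hat W+O(R^{-1/2})
=\tfrac12|w|^2+\bar v\cdot\dot\theta+\hat W+O(R^{-1/2}).
\end{aligned}
\end{equation}
The last equality uses $|\bar v|=U$ and $\bar v\perp V_0$. The Lagrangian $\mL$ is $\mathcal Z$-periodic and has the same Euler--Lagrange equation as $\tilde L$.

\subsection{The schedule of the pendulums}

A \emph{turn} of $\nu$ is an interval of the $\vs$-axis between consecutive points where $\bar\Phi_\nu\in2\pi\Z$. It is \emph{active} if $\Phi_\nu(\bar v)\le3a_0(\bar v)$ at some point of its closure. We say that $\nu$ is active at $\vs$ if $\vs$ lies in an active turn, taking turns closed on the left. Put $\kappa_\nu(\vs)=\operatorname{sign}\cos\bar\Phi_\nu(\vs)$ on the active turns, and $\kappa_\nu=1$ elsewhere. By \eqref{freq}, all turns have length $O(m^2)$, and $\bar\Phi_\nu'\approx m^{-2}$ on the active ones. So the jumps of $\kappa_\nu$ are at mutual distance $\gtrsim m^2$.

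A \emph{cell} is a closed interval of the $\vs$-axis on which $\phi$ runs between consecutive multiples of $\pi$. Cells have length $\approx\eta m^2$. For each jump of $\kappa_\nu$, take a cell containing it, or a neighbor of that cell, in which $\cos\phi$ changes sign in the same direction as $\kappa_\nu$. We call it a \emph{switching cell} of $\nu$. Move each jump to the zero of $\cos\phi$ in its switching cell, and write the resulting function as $\cos\bar\zeta_\nu(\vs)$, with $\bar\zeta_\nu\in\{0,\pi\}$. Then
\begin{equation}\label{fav}
\cos(\phi+\bar\zeta_\nu)=|\cos\phi|\qquad\text{on the switching cells of }\nu .
\end{equation}
Let $\mB$ be the union, over all $\nu$, of the switching cells and their neighbors. Outside $\mB$ we have $\cos\bar\zeta_\nu=\kappa_\nu$. An interval of length $\Delta$ meets $\mB$ in a set of measure $O(\eta(\Delta+m^2))$.

We define the closed, $V_0$-invariant set $\mC\subset\R^\Gamma$ by the conditions
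\begin{equation}\label{C}
\begin{gathered}
|b|\le\tfrac12,\qquad|\varphi_\tau(z)|\le1\ \text{ for all locks }\tau,\\
\zeta_\nu\in[-1,\pi+1]\ \text{ if $\vs$ is in a switching cell of $\nu$},\qquad|\zeta_\nu-\bar\zeta_\nu(\vs)|\le1\ \text{ otherwise}.
\end{gathered}
\end{equation}

Let us describe $\hat W$ on $\mC$. The weights $c_\tau$ are evaluated at $\sE(\mu(\vs))$, and $c_{\nu0},c_{\nu1},c_{\nu2}$ denote those of the three marked triangles with index $\nu$. The locks contribute
\[
Q:=\sum_{\tau\ \mathrm{lock}}c_\tau\big(1-\cos\varphi_\tau(z)\big).
\]
By Lemmas \ref{lem:stiff} and \ref{lem:curve},
\begin{equation}\label{Q}
Q\gtrsim\eta^4|z|^2,\qquad|\hat W(\theta)-\hat W(\theta-z)-Q|\le\ell^C\eta^8|z|\le\tfrac12Q+O(\eta^{12}).
\end{equation}
Using \eqref{weak} and \eqref{ff} for the marked triangles, we get
\begin{equation}\label{W}
\hat W=\bar W(\vs)+Q+\sum_\nu P_\nu(\zeta_\nu)-\sum_\nu c_{\nu2}\cos(\bar\Phi_\nu+\psi_\nu+\zeta_\nu)+O(\eta^8|z|+\eta^{12}),
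\end{equation}
where $\bar W=O(1)$ depends only on $\vs$, and
\[
P_\nu(\zeta):=c_{\nu0}(1-\cos2\zeta)-c_{\nu1}\cos(\phi+\zeta)+c_{\nu1}\cos(\phi+\bar\zeta_\nu).
\]
Note that $P_\nu(\bar\zeta_\nu)=0$. For $\zeta^*\in\{0,\pi\}$,
\begin{equation}\label{P}
P_\nu(\zeta^*+\rho)-P_\nu(\zeta^*)=2c_{\nu0}\sin^2\rho+c_{\nu1}\cos(\phi+\zeta^*)(1-\cos\rho)+c_{\nu1}\sin(\phi+\zeta^*)\sin\rho .
\end{equation}
The last term is at most $c_{\nu0}\sin^2\rho+O(\eta^{12})$ in modulus. Put $\mathcal V(\rho):=\eta^8\sin^2\rho+\eta^{10}\rho^2$. If $|\rho|\le1$, or if $|\rho|\le\pi+1$ and $\cos(\phi+\zeta^*)\ge1/4$, it follows that
\begin{equation}\label{well}
\ell^{-C}\mathcal V(\rho)-\ell^C\eta^{12}\le P_\nu(\zeta^*+\rho)-P_\nu(\zeta^*)\le\ell^C(\eta^8\rho^2+\eta^{12}).
\end{equation}

Finally, define $\mathcal G$ by
\begin{equation}\label{defG}
\hat W=\bar W(\vs)-\sum_\nu c_{\nu2}\,\kappa_\nu\cos(\bar\Phi_\nu+\psi_\nu)+\mathcal G .
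\end{equation}
On $\mC$ we have $\mathcal G=O(1)$ and
\begin{equation}\label{G}
\mathcal G\ge-\ell^C(\eta^{12}+\eta^{11}\mathbf 1_\mB(\vs)),\qquad
|\mathcal G|\lesssim\eta^{12}+\eta^{11}\mathbf 1_\mB(\vs)\quad\text{if }z=0,\ \zeta=\bar\zeta(\vs).
\end{equation}
Indeed, $P_\nu\ge-\ell^C\eta^{12}$ on $\mC$, by \eqref{fav}, \eqref{P} and \eqref{well}. On $\mB$ the terms with $c_{\nu2}$ are $O(\eta^{11})$. Outside $\mB$ the terms with $c_{\nu2}$ in \eqref{W} and in \eqref{defG} differ by $O(\eta^{11}|\zeta_\nu-\bar\zeta_\nu|)$, which is absorbed by \eqref{well} up to $O(\eta^{12})$.

\subsection{Estimates for the action}

All paths below are of class $H^1$ and take values in $\mC$. Let $l_*:=m^3\eta^{-11/2}$.

\begin{lemma}\label{lem:action}
There is a continuous $V_0$-invariant function $\mathcal S$ with the following properties. For a path on $[t_1,t_2]$, put
\[
\Delta=\vs(t_2)-\vs(t_1),\qquad \mathcal I=\int_{t_1}^{t_2}\mL\,dt-\mathcal S(\theta(t_2))+\mathcal S(\theta(t_1)).
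\]
\emph{(i)} If $\Delta\ge0$, then $t_2-t_1\le2\Delta+O(R^{-2})\int|w|^2$ and
\[
\mathcal I\ge\int_{t_1}^{t_2}\big(\tfrac14|w|^2+\ell^{-C}\eta^{11}|b|^2\big)dt-\ell^C(\eta^{12}\Delta+m^2).
\]
\emph{(ii)} Let $\theta^1,\theta^2\in\mC$, with $\vs(\theta^i)\notin\mB$ and $\Delta=\vs(\theta^2)-\vs(\theta^1)\ge2l_*$. There is a path from $\theta^1$ to a point of $\theta^2+\mathcal Z$ such that
\[
\mathcal I\le\ell^C\Big(\eta^{11}l_*\big(|b(\theta^1)|^2+|b(\theta^2)|^2\big)+\eta^{12}\Delta\Big),
\]
where $b(\theta^i)$ denotes the value of the coordinate $b=b(\xi)$ at $\theta^i$.
\end{lemma}

\begin{proof}
We first isolate total derivatives in \eqref{L}. By \eqref{coord}, \eqref{freq} and \eqref{kin},
\[
\bar v\cdot\dot\theta=\frac d{dt}\big(U^2\vs+\bar v\cdot\xi\big)-\dot\vs\,\bar v'\cdot\xi,\qquad\dot\vs\,\bar v'\cdot\xi=O\big(m^{-1}(1+|w|)\big).
\]
Any piecewise continuous function $f(\vs)=O(1)$ satisfies, again by \eqref{kin},
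\begin{equation}\label{exact}
f(\vs)=\frac d{dt}\int_0^\vs f+O(|w|/R).
\end{equation}
As a function of $\bar\Phi_\nu$, the quantity $\kappa_\nu e^{i\bar\Phi_\nu}$ has mean $2/\pi$ on active turns and mean zero on the others. Hence
\[
\kappa_\nu e^{i\bar\Phi_\nu}=\tfrac2\pi\mathbf 1_{\{\nu\text{ active}\}}+G_\nu'(\bar\Phi_\nu),
\]
with $G_\nu$ Lipschitz and $|G_\nu|\le C$. Let $B_\nu(\vs)=c_{\nu2}G_\nu(\bar\Phi_\nu)/\bar\Phi_\nu'$. By \eqref{freq} and $c_{\nu2}'=O(1/R)$, we have $B_\nu=O(m^2)$ and $B_\nu'=c_{\nu2}G_\nu'(\bar\Phi_\nu)+O(m^{-3})$. Thus \eqref{kin} gives
\[
c_{\nu2}G_\nu'(\bar\Phi_\nu)e^{i\psi_\nu}=\frac d{dt}\big(B_\nu e^{i\psi_\nu}\big)+O\big(m^{-1}(1+|w|)\big).
\]
We take
\[
\mathcal S=U^2\vs+\bar v\cdot\xi+\int_0^\vs\Big(\bar W-\frac2\pi\sum_{\nu\text{ active}}c_{\nu2}\Big),\qquad
\mathcal U=\frac2\pi\sum_{\nu\text{ active}}c_{\nu2}(1-\cos\psi_\nu).
\]
From \eqref{L} and \eqref{defG} we obtain
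\begin{equation}\label{I}
\mathcal I=\int_{t_1}^{t_2}\Big(\tfrac12|w|^2+\mathcal U+\mathcal G+O\big(m^{-1}(1+|w|)\big)\Big)dt+O(m^2).
\end{equation}
By \eqref{tent}, the active $\psi_\nu$ include $b_0$ and, for each $j$, one of $b_j\pm b_{j+1}$. Hence $|b_j|\le\sum_{\nu\text{ active}}|\psi_\nu|$ for all $j$. Since $|\psi_\nu|\le1$, this gives
\[
\mathcal U\approx\eta^{11}|b|^2 .
\]

(i) By \eqref{kin}, $\dot\vs\ge\frac12-O(R^{-2})|w|^2$, which bounds $t_2-t_1$. By \eqref{exact},
\begin{equation}\label{timeB}
\int_{t_1}^{t_2}\mathbf 1_\mB(\vs)\,dt\lesssim\eta(\Delta+m^2)+R^{-1}\int_{t_1}^{t_2}|w|\,dt .
\end{equation}
Insert these two bounds and \eqref{G} in \eqref{I}, and use $m^{-1}\le\eta^{12}$.

(ii) We take a path of duration $\Delta$ with $\dot\vs=1$, and we describe its other coordinates.
\begin{itemize}
\item The vector $\xi$ goes linearly to $0$ in an initial time $l_*$, and from $0$ to its final value in a final time $l_*$. Since $m^6/l_*=\eta^{11}l_*$, this costs $O(\eta^{11}l_*|b(\theta^i)|^2)$ at the end $\theta^i$.
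\item In the first and in the last unit of time, $(z,\zeta)$ is joined linearly to $(0,\bar\zeta)$. This costs $O(m^2)$.
\item In between, $z=0$ and $\zeta=\bar\zeta(\vs)$, except that each jump of $\bar\zeta_\nu$ is replaced by a linear passage of duration $m$, inside its switching cell. There are $O(\Delta/m^2)$ jumps, and each costs $O(m)$.
\item The component $\theta_0$ has constant velocity $\Omega+y_0+O(1/\Delta)$. This is possible because its endpoint is prescribed only modulo $\mathcal Z$.
\end{itemize}
This path lies in $\mC$. The bound follows from \eqref{I} and \eqref{G}, because $m^2\le\eta^{12}\Delta$.
\end{proof}

Given a large integer $n$, choose $\theta^\pm\in\mC$ with $\vs(\theta^\pm)\notin\mB$ and $\pm\vs(\theta^\pm)\ge n$. We minimize $\int\mL\,dt$ over all paths in $\mC$, \emph{of any duration}, from $\theta^-$ to $\theta^++V_0$. By Lemma \ref{lem:action} there are such paths, and along a minimizing sequence the durations and the $H^1$ norms are bounded. The durations are also bounded below, because the component in $\Pi$ has to cover a fixed distance. Since $\mC$ is closed and $\mL$ is convex in the velocity, a minimizer $\theta(t)$ exists.

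\subsection{Minimizers do not touch the constraints}

We use the following form of the hole-filling argument.

\begin{lemma}\label{lem:hole}
Let $l,\Lambda\ge1$ and $\delta\ge1/R$. Let $\mE\ge0$ and $\Xi(r):=\int_{|t-t_0|\le r}\mE\,dt$. Suppose that $\Xi(\Lambda l/\eta)\le R$ and
\[
\Xi(r)\lesssim\Lambda\big(\Xi(r+l)-\Xi(r)\big)+\delta(r+l)\qquad\text{for }0\le r\le\Lambda l/\eta-l .
\]
Then $\Xi(\Lambda l)\lesssim\delta\Lambda l$.
\end{lemma}

\begin{proof}
With $\Lambda'=\ell^C\Lambda$ and $q=\Lambda'/(1+\Lambda')$, the hypothesis reads $\Xi(r)\le q\,\Xi(r+l)+(1-q)\ell^C\delta(r+l)$. Iterate it $\lceil4\Lambda'\ell\rceil$ times, starting from $r=\Lambda l$. The choice of $A$ keeps $r$ in the allowed range. We get $\Xi(\Lambda l)\le R^{-2}R+\ell^C\delta l(\Lambda+\Lambda'+1)$.
\end{proof}

We call a time \emph{inner} if $\vs$ is between $\vs(\theta^-)$ and $\vs(\theta^+)$ and farther from both than a certain distance, independent of $n$. This distance is increased from one step of the next proof to the following one.

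\begin{lemma}\label{lem:int}
At every inner time $t_0$ the minimizer lies in the interior of $\mC$, and
\[
\int_{|t-t_0|\le m^3}|w|^2\,dt\le m^3 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the variables $b$.} Let $t_1<t_2$, with $\vs(t_i)\notin\mB$ and $\Delta\ge2l_*$. We can replace the minimizer on $[t_1,t_2]$ by the path of Lemma \ref{lem:action}(ii), and translate the remaining part in time and by a vector of $\mathcal Z$. Hence, by Lemma \ref{lem:action}(i),
\begin{equation}\label{block}
\int_{t_1}^{t_2}\big(|w|^2+\eta^{11}|b|^2\big)dt\lesssim\eta^{11}l_*\big(|b(t_1)|^2+|b(t_2)|^2\big)+\eta^{12}\Delta .
\end{equation}
Let $T=\eta^{-1/2}l_*$. Choose $t_1<t_0<t_2$ with $\vs(t_i)\notin\mB$ and with $\vs(t_0)-\vs(t_1)$ and $\vs(t_2)-\vs(t_0)$ in $[3T,4T]$. Then the left side of \eqref{block} is $O(\eta^{11}l_*)$, and so it is at most $m^3$. By Lemma \ref{lem:action}(i), $t_2-t_1\le17T$. By \eqref{kin} and the Cauchy--Schwarz inequality,
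\begin{equation}\label{clock}
|\vs(t)-\vs(t_0)-(t-t_0)|\le1\qquad\text{on }[t_1,t_2].
\end{equation}
In particular $[t_1,t_2]\supset[t_0-2T,t_0+2T]$, which proves the bound on $w$.

By \eqref{timeB}, we have $\vs\notin\mB$ on at least half of each of the intervals $[t_0-2T,t_0-T]$ and $[t_0+T,t_0+2T]$. So each of them contains a time at which $\vs\notin\mB$ and $|b|^2\lesssim l_*/T=\eta^{1/2}$. Between these two times, \eqref{block} bounds the integral by $O(\eta^{11}l_*\eta^{1/2})$. By \eqref{kin},
\[
\Big|\frac d{dt}|b|^2\Big|\lesssim\frac{|b||w|}{m^3}\le\frac{|w|^2+\eta^{11}|b|^2}{\eta^{11}l_*}.
\]
We conclude that $|b(t_0)|^2\lesssim\eta^{1/2}$.

\smallskip
In the next two steps we change only $z$ or only $\zeta$, and we keep the time parametrization. The kinetic term $\frac12|\dot\theta-\Omega-y_0|^2$ in \eqref{L} splits according to \eqref{coord}. Given $r$ and $l$, let $\chi(t)$ be $0$ for $|t-t_0|\le r$, equal to $1$ for $|t-t_0|\ge r+l$, and linear in between. The hypothesis $\Xi(\Lambda l/\eta)\le R$ of Lemma \ref{lem:hole} will always follow from Step 1.

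\smallskip
\emph{Step 2: the locks.} Take $l=\eta^{-2}$ and $\mE=|\dot z|^2+Q$, and replace $z$ by $\chi z$. The new path lies in $\mC$, the term $Q$ does not increase, and $|\dot\chi z|^2\le\eta^4|z|^2\lesssim Q$. By minimality and \eqref{Q}, Lemma \ref{lem:hole} applies with $\Lambda=1$ and $\delta=\eta^{12}$. So
\[
\int_{|t-t_0|\le\eta^{-2}}\big(|\dot z|^2+\eta^4|z|^2\big)dt\lesssim\eta^{10}.
\]
On this interval both the mean and the total variation of $|z|^2$ are $O(\eta^8)$. Hence $|z(t_0)|\lesssim\eta^4$.

\smallskip
\emph{Step 3: the pendulums.} Take $l=m\eta^{-4}$, and consider the window $|t-t_0|\le m\eta^{-7}$. By \eqref{freq} and \eqref{clock}, $\phi$ varies there by $O(\eta^{-8}/m)=O(\eta^4)$. Put $\mathcal K_\nu=[0,\pi]$ if at time $t_0$ we are in a switching cell of $\nu$ and $|\cos\phi|\le1/2$. Otherwise put $\mathcal K_\nu=\{\bar\zeta_\nu(\vs(t_0))\}$. Throughout the window, \eqref{C} allows all values $\zeta_\nu\in\mathcal K_\nu$. In the second case $\bar\zeta_\nu$ is constant on the window, and by \eqref{fav} we have $\cos(\phi+\bar\zeta_\nu)\ge1/4$ whenever $\vs$ is in a switching cell of $\nu$.

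We first bound the velocity. Fix $\zeta^0\in\prod\mathcal K_\nu$ and replace $\zeta$ by $\zeta^0+\chi(\zeta-\zeta^0)$. This changes $\hat W$ by $O(\eta^8)$, and $m^2/l^2=\eta^8$. So Lemma \ref{lem:hole} applies with $\mE=m^2|\dot\zeta|^2$, $\Lambda=1$ and $\delta=\eta^8$. Therefore
\begin{equation}\label{vel}
\int_{|t-t_0|\le l}m^2|\dot\zeta|^2dt\lesssim\eta^8l\qquad\text{at all inner times }t_0 .
\end{equation}

Now write $\zeta=\hat\zeta+\rho$, where $\hat\zeta_\nu$ is the point of $\mathcal K_\nu$ nearest to $\zeta_\nu$, and replace $\zeta$ by $\hat\zeta+\chi\rho$. The new path lies in $\mC$. Almost everywhere, for each $\nu$, either $\hat\zeta_\nu$ has zero derivative or $\rho_\nu=\dot\rho_\nu=0$. So the diagonal form in \eqref{ff} has no cross terms between $\hat\zeta$ and $\rho$, or between $\hat\zeta$ and $\chi\rho$. By \eqref{vel}, the error in \eqref{ff} contributes $O(\eta^{13}(r+l))$ to either action. By \eqref{W} and Step 2, on both paths
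\[
\hat W=\bar W+Q+\sum_\nu P_\nu+O(\eta^{11}).
\]
Where $\rho_\nu\ne0$ we have $\hat\zeta_\nu\in\{0,\pi\}$, and \eqref{well} applies with $\zeta^*=\hat\zeta_\nu$, both to $\rho_\nu$ and to $\chi\rho_\nu$. Finally, $m^2|\dot\chi\rho_\nu|^2\le\eta^8\rho_\nu^2\le\eta^{-2}\mathcal V(\rho_\nu)$. Thus minimality gives the hypothesis of Lemma \ref{lem:hole} with
\[
\mE=m^2|\dot\rho|^2+\sum_\nu\mathcal V(\rho_\nu),\qquad\Lambda=\eta^{-2},\qquad\delta=\eta^{11}.
\]
We obtain $\int_{|t-t_0|\le m\eta^{-6}}\mE\,dt\lesssim m\eta^5$. At some time of this interval, therefore, $|\rho|^2\lesssim\eta$. Since $m\eta^4|\dot\rho_\nu\sin\rho_\nu|\le\mE$, the function $\int_0^{\rho_\nu}|\sin\alpha|\,d\alpha$ has total variation $O(\eta)$ on the interval. Hence $|\rho(t_0)|^2\lesssim\eta$.

So $\zeta_\nu(t_0)\in(-1,\pi+1)$. Moreover $|\zeta_\nu-\bar\zeta_\nu|<1$ at $t_0$, unless $\vs(t_0)$ is in the interior of a switching cell of $\nu$. Together with Steps 1 and 2, this shows that $\theta(t_0)$ is an interior point of $\mC$.
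\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:orbit}]
By Lemma \ref{lem:int}, the minimizer solves the Euler--Lagrange equation at inner times. With $y=\pa_{\dot\theta}\tilde L$, it gives an orbit of $\tilde H$. Thus $|\dot y|\lesssim1$ and $w=y-\bar y(\vs)+O(R^{-1/2})$. By \eqref{clock}, the vector $y-\bar y(\vs)$ varies by $O(1)$ on time intervals of unit length. The integral bound of Lemma \ref{lem:int} then gives $|y-\bar y(\vs)|+|w|\lesssim m^{3/2}$ at inner times. Hence $\tilde H=H$ near this part of the orbit, and by \eqref{kin} both inequalities of the proposition hold there.

Shift time so that $\vs(0)=0$. Since $|\dot\vs|\le2$ at inner times, all times $|t|\le n/4$ are inner when $n$ is large. After a translation by $\mathcal Z$, the point $(\theta(0),y(0))$ lies in a compact set independent of $n$. Along a subsequence $n\to\infty$ these points converge, and the orbit of the limit has the required properties for all $t\in\R$.
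\end{proof}

\section{Back to the Kirchhoff equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $C_*=C_*(s)$ so that $\ell^{C_*}\ge m^5$ and $\ell^{C_*}\ge\max\Gamma$. Mollifying $F$ preserves the hypotheses, so at the cost of an error $\e^2$ we may assume that $F$ is smooth. By Lemma \ref{lem:curve}(ii), there is a smooth function $\mu:\R\to[0,\ell^{-3}]$ with
\[
\mathcal M(\mu(\vs))=F(2\beta^{-3}\vs)^2,\qquad
|\mu'|\lesssim\frac{\e\cdot\e^5m^{-5}\cdot\beta^{-3}}{R\e^3}\approx\frac{m^{-5}}R .
\]
Hence $|\mu'|\le m^{-4}R^{-1}$, and Proposition \ref{prop:orbit} gives an orbit $(\theta,y)(t')$ and a function $\vs(t')$. Along this orbit $\beta y=\sE(\mu(\vs))+O(m^2/R)$, so $1/R\le\beta y_k\le\ell$ by Lemma \ref{lem:curve}(i).

Let $u$ be the solution of \eqref{K} given by Proposition \ref{prop:nf}, with $t'=0$ at $t=0$, and put $\sigma(t)=2\beta^{-3}\vs(t'(t))$. By \eqref{back},
\[
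\mN_s(t)^2=F(\sigma(t))^2+O(\e^3m^2),\qquad\sigma'(t)=1+O(m^2/R)\qquad\forall t\in\R .
\]
Since $F\ge\e$, this implies \eqref{main}. The set $\Gamma$ was constructed from $s$ and $R$ alone.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:osc}]
Let $s_0=0$ and $s_{j+1}-s_j=\Theta(m_j+\frac12)$. On $[s_j,s_{j+1}]$ put
\[
F(t)=A_\e+B_\e\sin\Big(2\pi\frac{t-s_j}{s_{j+1}-s_j}\Big).
\]
Then $\operatorname{Lip}(F)\le4\pi B_\e/(3\Theta)\le\e^5\ell^{-C_*}$. Apply Theorem \ref{thm:main}, and take $t_j=\sigma^{-1}(s_j)$ and $\bar t_j=\sigma^{-1}((s_j+s_{j+1})/2)$. All the assertions follow from \eqref{main}, since $R$ is large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:growth}]
Apply Theorem \ref{thm:main} with $\e/2$ in place of $\e$, with $4M$ in place of $M$, and with $R=8M/\e$. Take for $F$ the function that starts at $F(0)=\e/2$, increases with the largest allowed slope up to $\e/2+2M\e$, and is constant before and after.
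\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:range}]
If $u$ solves \eqref{K} and $n$ is a positive integer, then $n^{-1}u(nt,nx)$ is also a solution, and its norm is $n^{s-1}\mN_s(nt)$. Put $\e=an^{1-s}$, $M=b/a$ and $R=M/\e$. Fix $n$ so large that $R\ge R_0$ and that $a\e\ell^{C_*}$ and $\ell^{C_*}/R$ are at most $\delta$. For $\nu$ small enough, Theorem \ref{thm:main} applies to the function $n^{1-s}F(t/n)$. Rescaling the resulting solution completes the proof.
\end{proof}

\end{document}
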